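# Heegner cycles and Tate–Shafarevich groups over ring class fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Tate–Shafarevich classes of a newform of even weight at least four become classes of algebraic cycles over solvable extensions, for every coefficient prime outside an explicit finite set. This extends to higher weight the theorem of Çiperiani and Wiles on solvable points of genus one curves. More precisely, when the residual image is not solvable, Heegner cycles generate the whole Bloch–Kato Selmer group over a tower of ring class fields. Nothing is assumed on the analytic rank, on the shape of the level or on the slope.

## 1. Introduction

**1.1.** Let $f=\sum a_nq^n\in S_{2r}(\Gamma_0(N))$ be a newform with $r\ge2$. Fix a prime $p\nmid N$ and an embedding of the field of coefficients of $f$ in a finite extension $E/\mathbf Q_p$, with ring of integers $\mathcal O$ and uniformiser $\varpi$. The self-dual twist $\rho:G_{\mathbf Q}\to \mathrm{Aut}(V)$ of the Galois representation of $f$ is a direct summand of $H^{2r-1}(W_{\bar{\mathbf Q}},E(r))$, where $W$ is a Kuga–Sato variety [Sch90]. Choose a stable lattice $T\subset V$, put $A=V/T$, and let $\bar\rho$ be the representation on $T/\varpi$.

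For a number field $L$ there is an Abel–Jacobi map, defined on homologically trivial cycles,
$$CH^r(W_L)_0\otimes E\longrightarrow \mathrm{Sel}(L,V).$$
Bloch and Kato [BK90] conjecture that it is surjective. Following Nekovář [Nek92], let $Ш(L)$ be the cokernel of the induced map to $\mathrm{Sel}(L,A)$. The conjecture says that $Ш(L)$ is finite, and it is open in general.

**1.2.** For an elliptic curve, a class in $Ш(\mathbf Q)$ dies in $Ш(L)$ exactly when the corresponding genus one curve has an $L$-point. Çiperiani and Wiles [ÇW08] proved that for semistable elliptic curves over $\mathbf Q$ one can take $L$ solvable, whatever the rank. We study the same question in higher weight: is every element of $\mathrm{Sel}(\mathbf Q,A)$ accounted for by algebraic cycles defined over a solvable extension?

**1.3.** Let $K$ be an imaginary quadratic field of discriminant $D$. Write $K[c]$ for its ring class field of conductor $c$, and $K[\infty]$ for the union of the $K[c]$ with $c$ prime to $ND$. Put $\mathrm{Sel}(K[\infty],A)=\varinjlim\mathrm{Sel}(K[c],A)$. Our main result is the following.

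**1.4. Theorem** (cf. Theorem 4.2). *Assume that*

1. *$p\nmid 2(2r-1)!\,N\varphi(N)$;*
2. *$D<-3$ is odd, and every prime dividing $Np$ splits in $K$;*
3. *the image of $\bar\rho$ is not solvable.*

*Then every element of $\mathrm{Sel}(K[\infty],A)$ is the image of an $E$-linear combination of Heegner cycles. In particular $\varinjlim Ш(K[c])=0$.*

**1.5. Corollary.**

(a) *Assume only (1). Every element of $Ш(\mathbf Q)$ dies in $Ш(L)$ for some solvable Galois extension $L/\mathbf Q$. If (3) holds, $L$ can be taken metabelian.*

(b) *Assume (1)–(3). For every $x\in\mathrm{Sel}(K[c],V)$ and $n\ge1$ there is a ring class field $L\supset K[c]$ over which $x$ is congruent, modulo $p^nH^1(L,T)$, to the class of an $E$-linear combination of Heegner cycles.*

Part (b) says that over $K[\infty]$ the surjectivity predicted by Bloch and Kato holds up to $p$-adic closure.

**1.6.** Earlier results in higher weight concern a fixed number field. When the Heegner class over $K$ is non-zero, Nekovář [Nek92] proved that $Ш(K)$ is finite, and Masoero [Mas19] described its structure through derivative classes. Castella and Hsieh [CH18] studied anticyclotomic twists.

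In arbitrary rank, derivative classes can be used to generate Selmer groups once Kolyvagin's conjecture is known. Cases of that conjecture in higher weight are proved in [Wan23], [LPV24], using Iwasawa main conjectures and hypotheses on the level and on the ramification of $\bar\rho$. We use neither Kolyvagin's conjecture nor a main conjecture. Over $\bar{\mathbf F}_q$, a surjectivity statement with torsion coefficients was proved for certain threefolds by Schoen [Sch99].

**1.7.** The finitely many primes excluded by (1) are not treated here, so for them the question in 1.2 remains open. Assumption (1) is inherited from the non-vanishing theorem of [CH18], and is also used in 3.4–3.5. Assumption (3) is harmless for that question, as the solvable case is elementary (see 4.5).

**1.8.** The strategy goes back to [ÇW08]: one moves a Selmer class up the anticyclotomic tower, where Heegner classes do not vanish, and captures it inside a larger Selmer group generated by ramified derivative classes. We carry this out in three steps.

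1. A congruence modulo $p^n$ transports the class to a lattice in a sum of twists $V\otimes\chi$ with non-zero Heegner classes.
2. After relaxing the local conditions at suitable primes, the class becomes divisible by an arbitrarily large power of $p$.
3. Derivative classes generate the relaxed Selmer groups of the twists up to an error of bounded exponent.

The last step is a variant of Kolyvagin's descent, in the style of [BD90], [McC91], [ÇW08].

The difficulty specific to higher weight lies in the first step, because congruences need not respect the Bloch–Kato condition at $p$. In weight two this is controlled by the norm map on formal groups. Here we combine Perrin-Riou's theorem on universal norms with the two-variable regulator of Loeffler and Zerbes.

**1.9. Structure of the paper.** Section 2 collects the facts we need on Heegner cycles. Section 3 deals with Selmer groups and the condition at $p$. Section 4 reduces the main theorem to a statement about twists. Derivative classes are constructed in Section 5, and the proof is completed in Section 6.

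**1.10. Notation and conventions.** Frobenius elements $\mathrm{Fr}_\ell$ are arithmetic, and $\tau\in G_{\mathbf Q}$ is a complex conjugation. We write $\mathcal P$ for the absolute Galois group of the maximal solvable extension of $\mathbf Q$. For a torsion element $x$ of a $\mathbf Z_p$-module, $o(x)$ is the least $u\ge0$ with $p^ux=0$. Except in 4.5, assumptions (1)–(3) are in force; in particular $p>2r\ge 4$.

## 2. Heegner cycles

**2.1. The Galois representation.** The determinant gives a perfect alternating pairing $\langle\,,\rangle:T\times T\to\mathcal O(1)$. For $\ell\nmid Np$ we have, on $T$,
$$\mathrm{Fr}_\ell^2-b_\ell\,\mathrm{Fr}_\ell+\ell=0,\qquad b_\ell=\ell^{1-r}a_\ell. \tag{2.1.1}$$
The representation $V$ is pure of weight $-1$ at every finite place. At $p$ it is crystalline with Hodge–Tate weights $r$ and $1-r$.

**2.2. Lemma.** *The group $\rho(\mathcal P)$ contains $-1$ and spans $\mathrm{End}(T)$ over $\mathcal O$.*

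*Proof.* By (3), $\bar\rho(\mathcal P)$ is a non-trivial perfect group. It therefore lies in $SL_2$ and acts absolutely irreducibly. This gives the second claim, by Burnside's theorem and Nakayama's lemma.

By Dickson's classification $\bar\rho(\mathcal P)$ has even order, so it contains $-1$, the only involution in $SL_2$. If $g\in\mathcal P$ and $\bar\rho(g)=-1$, then $\rho(g)^{p^j}$ tends to $-1$. ∎

In particular $A$ has no invariants over solvable extensions $L$ of $\mathbf Q$, and $H^1(L,T)$ is torsion free for such $L$.

**2.3. The classes $y_c$.** Let $Y=Y_0(N)$, viewed as a stack, let $\mathcal E$ be the universal elliptic curve, and put $\mathcal L=(\mathrm{Sym}^{2r-2}T_p\mathcal E)(1-r)$. Scale the projection $H^1(Y_{\bar{\mathbf Q}},\mathcal L(1))\to V$ so that it takes values in $T$.

Fix an ideal $\mathfrak N\subset\mathcal O_K$ with $\mathcal O_K/\mathfrak N\simeq\mathbf Z/N$. For $c$ prime to $ND$ it determines the usual Heegner point $x_c\in Y(K[c])$ of conductor $c$. The element $\beta=p^{v_p(c)}\sqrt D$ acts on $T_p\mathcal E_{x_c}$ with trace zero, so $\beta^{r-1}$ is a section of $\mathcal L$ at $x_c$. Let $y_c$ be its image under
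$$H^0(x_c,\mathcal L)\to H^2(Y_{K[c]},\mathcal L(1))\to H^1\big(K[c],H^1(Y_{\bar{\mathbf Q}},\mathcal L(1))\big)\to H^1(K[c],T).$$
Up to a non-zero scalar, $y_c$ is the Abel–Jacobi class of the Heegner cycle over $x_c$ [Nek95, II]. It belongs to $\mathrm{Sel}(K[c],T)$ [Nek00].

**2.4. Proposition** (cf. [Nek92, §6]). *Let $\ell\nmid Npc$ be inert in $K$. Fix a place of $\bar{\mathbf Q}$ above $\ell$ and put $\Phi=\mathrm{Fr}_\ell^2$. Then:*

1. *$\mathrm{cor}_{K[c\ell]/K[c]}\,y_{c\ell}=b_\ell\,y_c$;*
2. *for $g\in G_K$, the classes $gy_{c\ell}$ and $gy_c$ are unramified at this place, and their values at Frobenius satisfy $(gy_{c\ell})(\Phi)=\mathrm{Fr}_\ell\cdot(gy_c)(\Phi)$ in $T/(\Phi-1)T$.*

*Proof.* The conjugates of $x_{c\ell}$ over $K[c]$ are the $\ell+1$ points $\ell$-isogenous to $x_c$. An $\ell$-isogeny carries $\beta^{r-1}$ to $\ell^{r-1}\beta^{r-1}$. This gives (1).

The curve $\mathcal E_{gx_c}$ has supersingular reduction, so its $\ell$-isogenies reduce to the Frobenius isogeny. Hence the reduction of the pair $(gx_{c\ell},\beta)$ is the $\mathrm{Fr}_\ell$-conjugate of the reduction of $(gx_c,\beta)$. The construction in 2.3 commutes with reduction, whence (2). ∎

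**2.5. Twists.** A *ring class lattice* is a free $\mathcal O$-module $R$ of finite rank on which $G_K$ acts through some $\mathrm{Gal}(K[c]/K)$, with $c$ prime to $ND$. We write $T_R,V_R,A_R$ for $T\otimes R$, $V\otimes R$, $A\otimes R$, and $R^\vee$ for the $\mathcal O$-dual.

A character $\chi$ of $\mathrm{Gal}(K[\infty]/K)$ of finite order is such a lattice, after enlarging $\mathcal O$. If $c_\chi$ is its conductor, set
$$z_\chi=\mathrm{cor}_{K[c_\chi]/K}(y_{c_\chi}\otimes1)\in H^1(K,T_\chi).$$
We call $\chi$ *regular* if $\chi^2\neq1$ and $z_\chi\ne0$.

**2.6. Theorem** (Castella–Hsieh). *Let $c_0$ be prime to $NDp$. All but finitely many finite order characters of $\mathrm{Gal}(K[c_0p^\infty]/K)$ are regular.*

Indeed, [CH18, Theorem 4.9] expresses the logarithm of $z_\chi$ at a prime above $p$ as a value of an anticyclotomic $p$-adic $L$-function. By [CH18, §3] only finitely many of these values vanish. Neither result requires $f$ to be ordinary. For finite order $\chi$, the generalised Heegner classes used there are non-zero multiples of the classical ones; see [BDP17, §4].

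## 3. Selmer groups

**3.1. Local conditions.** Let $R$ be a ring class lattice and $v$ a finite place of $K$. By purity $H^0(K_v,V_R)=0$, and $H^1(K_v,V_R)=0$ if $v\nmid p$. The Bloch–Kato subspace $H^1_f(K_v,V_R)$ gives conditions on $T_R$ by preimage and on $A_R$ by image.

We use the following standard facts [Rub00, Chapter 1].

- The image of $H^1_f(K_v,T_R)$ in $H^1(K_v,T_R/p^j)$ equals the preimage of $H^1_f(K_v,A_R)$. This defines $H^1_f(K_v,T_R/p^j)$.
- This is the unramified subgroup if $v\nmid p$ and $T_R$ is unramified at $v$.
- The conditions for $T_R/p^j$ and $T_{R^\vee}/p^j$ are exact annihilators under local duality.

For a finite set $Q$ of places, $\mathrm{Sel}^Q$ is defined by dropping the conditions at $Q$, and $\mathrm{Sel}_Q$ by requiring local triviality at $Q$. By Lemma 2.2,
$$\mathrm{Sel}^Q(K,T_R/p^j)=\mathrm{Sel}^Q(K,A_R)[p^j].$$

**3.2. Lemma.** *Suppose that each $v\in Q$ is prime to $p$, and that $G_{K_v}$ acts trivially on $T_R/p^M$ and on $\mu_{p^M}$. If $\mathrm{Sel}_Q(K,T_{R^\vee}/p^M)=0$, then $\mathrm{Sel}^Q(K,A_R)[p^M]$ is free over $\mathbf Z/p^M$.*

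*Proof.* Let $j\le M$. The group $\mathrm{Sel}_Q(K,T_{R^\vee}/p^j)$ injects into $\mathrm{Sel}_Q(K,T_{R^\vee}/p^M)$, so it vanishes. The Greenberg–Wiles formula [NSW08, 8.7.9] therefore expresses the order of $\mathrm{Sel}^Q(K,T_R/p^j)$ as a product over all places. The factor at $v$ is the order of the local condition divided by $\#H^0(K_v,T_R/p^j)$. It equals

- $\#(T_R/p^j)^{-1}$ at infinity;
- $\#(T_R/p^j)$ at $v\in Q$;
- $p^{jd_v}$ elsewhere, where $d_v=\dim_{\mathbf Q_p}H^1_f(K_v,V_R)$.

Thus $\#\mathrm{Sel}^Q(K,A_R)[p^j]=C^j$ for all $j\le M$, with $C$ independent of $j$. Freeness follows. ∎

**3.3. The condition at $p$ in a tower.** Put $\Gamma=\mathrm{Gal}(\mathbf Q_p(\mu_{p^\infty})/\mathbf Q_p)$. Iwasawa algebras carry the tautological Galois action, and $x(\chi)$ denotes the specialisation of a class $x$ at a character $\chi$.

If $a_p$ is not a unit, then $\bar\rho|_{G_{\mathbf Q_p}}$ is absolutely irreducible, because $2r<p$ [Edi92, Theorem 2.6]. The local $H^0$ and $H^2$ of all residual twists then vanish. So local Iwasawa cohomology is free of rank two and commutes with change of Iwasawa algebra. In this case we need two further results.

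**3.4. Theorem.** *Suppose that $a_p$ is not a unit.*

1. (Perrin-Riou [PR00]; see also [Ber05].) *If $x\in H^1(\mathbf Q_p,T\otimes\mathcal O[[\Gamma]])$ satisfies $x(\eta)\in H^1_f$ for every finite order character $\eta$ of $\Gamma$, then $x=0$.*

2. (Loeffler–Zerbes [LZ14, §4]; [LLZ10, §3].) *There are a free $\mathcal O[[\Gamma]]$-module $\mathcal C$ of rank two and linear maps $\mathrm{ev}_\eta$ on its fibres at finite order characters $\eta$, with the following property. Let $F_\infty/\mathbf Q_p$ be an unramified $p$-adic Lie extension and $G=\mathrm{Gal}(F_\infty(\mu_{p^\infty})/\mathbf Q_p)$. Then there is an $\mathcal O[[G]]$-linear map*
$$\mathrm{Col}:H^1(\mathbf Q_p,T\otimes\mathcal O[[G]])\to\mathcal C\otimes_{\mathcal O[[\Gamma]]}\mathcal O[[G]]$$
*such that, on the fibre at any finite order character $\chi$ of $G$, the kernel of $\mathrm{ev}_{\chi|_\Gamma}\circ\mathrm{Col}$ is $H^1_f(\mathbf Q_p,V\otimes\chi)$. For $F_\infty=\mathbf Q_p$ the map $\mathrm{Col}$ is injective, so its cokernel is torsion.*

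Let us indicate how these statements are read off from the references. Up to torsion, universal norms come from the largest subrepresentation with positive Hodge–Tate weights. That subrepresentation is zero here, which gives (1).

In (2), $\mathcal C=(\varphi^*\mathbf N)^{\psi=0}$, where $\mathbf N$ is the Wach module of $T(r-1)$. The map $\mathrm{Col}$ is $1-\varphi$ followed by a trivialisation of the Yager module. By definition the two-variable regulator factors through $\mathrm{Col}$, and $\mathrm{ev}_\eta$ is evaluation of the Mellin transform. By [LZ14, Theorem 4.15] the regulator interpolates the dual exponential, up to factors which are invertible by purity. The kernel of the dual exponential is $H^1_g=H^1_f$. This factorisation also underlies [BL21].

**3.5. Proposition.** *Let $c_0$ be prime to $NDp$, let $\mathcal G=\mathrm{Gal}(K[c_0p^\infty]/K)$ and let $\Lambda=\mathcal O[[\mathcal G]]$. Let $v$ be a finite place of $K$ and $x\in H^1(K_v,T\otimes\Lambda)$. If $x(\chi)\in H^1_f(K_v,V_\chi)$ for all but finitely many finite order characters $\chi$ of $\mathcal G$, then this holds for all of them.*

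*Proof.* There is nothing to prove unless $v\mid p$, in which case $K_v=\mathbf Q_p$.

Suppose first that $a_p$ is a unit. Then $V|_{G_{K_v}}$ has a quotient $V^-$ of dimension one and Hodge–Tate weight $1-r$, and
$$H^1_f(K_v,V_\chi)=\ker\big(H^1(K_v,V_\chi)\to H^1(K_v,V^-_\chi)\big).$$
By purity, $H^0$ and $H^2$ of $V^-_\chi$ vanish for every $\chi$ of finite order. Let $T^-$ be the image of $T$ in $V^-$. Then $H^1(K_v,T^-\otimes\Lambda)$ is locally free on an open subset of $\mathrm{Spec}\,\Lambda[1/p]$ containing all such $\chi$, and its fibre at $\chi$ is $H^1(K_v,V^-_\chi)$. The image of $x$ vanishes on a dense subset of this reduced scheme, so it vanishes at every $\chi$.

Suppose now that $a_p$ is not a unit. The map $G_{K_v}\to\mathcal G$ factors through a group $G$ as in Theorem 3.4(2). As $p$ splits in $K$, this map identifies the inertia subgroup $\Gamma\subset G$ with the open subgroup $\mathrm{Gal}(K[c_0p^\infty]/K[c_0])$ of $\mathcal G$. Extend $\mathrm{Col}$ by base change to $\Lambda$ and write
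$$\mathrm{Col}(x)=\sum_i u_i\otimes g_i,\qquad u_i\in\mathcal C,$$
where the $g_i$ represent $\mathcal G/\Gamma$.

For all but finitely many $\eta$, the equality $\sum_i\chi(g_i)\,\mathrm{ev}_\eta(u_i)=0$ holds for every $\chi$ extending $\eta$. For these $\eta$ we get $\mathrm{ev}_\eta(u_i)=0$ for each $i$.

Choose a non-zero-divisor $\xi\in\mathcal O[[\Gamma]]$ which vanishes at the remaining $\eta$ and kills the cokernel of the cyclotomic map $\mathrm{Col}$. Then $\xi u_i=\mathrm{Col}(x_i)$ for a cyclotomic class $x_i$, all of whose finite order specialisations lie in $H^1_f$. By Theorem 3.4(1) we have $x_i=0$, hence $u_i=0$. So $\mathrm{Col}(x)=0$, and Theorem 3.4(2) concludes the proof. ∎

## 4. The main theorem and its reduction to regular twists

**4.1. Definition.** Let $\mathcal H\subset H^1(K[\infty],A)$ be the image of the $E$-span of the $G_K$-conjugates of the classes $y_c$. A class in $H^1(K,A_R)$ is *Heegner* if its restriction to $K[\infty]$ lies in
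$$\mathcal H\otimes R\subset H^1(K[\infty],A)\otimes R.$$

Heegner classes form an $\mathcal O$-module, and they are preserved by maps of ring class lattices. Whether a class is Heegner can be checked after enlarging $E$.

**4.2. Theorem.** *We have $\mathrm{Sel}(K[\infty],A)=\mathcal H$.*

We deduce this from the next result, which is proved in Section 6.

**4.3. Theorem.** *Let $R$ be a ring class lattice such that $R\otimes E$ is a sum of regular characters. Then every element of $\mathrm{Sel}(K,A_R)$ is Heegner.*

**4.4. Proof of Theorem 4.2.** Let $s\in\mathrm{Sel}(L,A)[p^n]$, where $L=K[c_0p^t]$ and $p\nmid c_0$. Keep the notation $\mathcal G,\Lambda$ of Proposition 3.5. Increasing $t$, we may assume that $t\geq 1$ and, by Theorem 2.6, that every finite order character of $\mathcal G$ which is non-trivial on $\mathrm{Gal}(K[c_0p^\infty]/L)\simeq\mathbf Z_p$ is regular.

Let $\gamma$ be a topological generator of this subgroup. For $m\ge n$ put
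$$P_m=\frac{\gamma^{p^m}-1}{\gamma-1},\qquad \nu_m=\frac{P_m-p^m}{\gamma-1},\qquad R_0=\Lambda/(\gamma-1),\qquad R_m=\Lambda/(P_m).$$
The characters occurring in $R_m$ are regular. By Shapiro's lemma we regard $s$ as an element of $\mathrm{Sel}(K,T_{R_0}/p^n)$.

In $R_m$ we have $(\gamma-1)\nu_m=-p^m$. So multiplication by $\nu_m$ defines a $\Lambda$-linear map
$$j_m:R_0/p^n\longrightarrow R_m/p^n.$$
It is a split injection of $\mathcal O$-modules. Indeed, $\Lambda$ is free over $\mathcal O[[\gamma-1]]$, and $\nu_m$ is a monic polynomial in $\gamma$ of degree less than $\deg P_m$.

We claim that
$$j_m(s)\in\mathrm{Sel}(K,T_{R_m}/p^n)\quad\text{for }m\gg0. \tag{4.4.1}$$
Only the finitely many places $v\mid Npc_0$ need attention. Fix one of them, and let $I_m$ be the image of $H^1_f(K_v,T_{R_m})$ in $H^1(K_v,T_{R_0}/p^n)$ under the projection $R_m\to R_0/p^n$. The $I_m$ form a decreasing sequence of finite groups. By compactness, their eventual value is the image of $\varprojlim_m H^1_f(K_v,T_{R_m})$.

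Since $\varprojlim R_m=\Lambda$, an element of this limit is a class $x\in H^1(K_v,T\otimes\Lambda)$ with $x(\chi)\in H^1_f$ for every finite order $\chi$ with $\chi(\gamma)\ne1$. By Proposition 3.5 the same holds when $\chi(\gamma)=1$. Therefore
$$I_m\subset H^1_f(K_v,T_{R_0}/p^n)\quad\text{for }m\gg0.$$

The rings $R_0$ and $R_m$ are complete intersections over $\mathcal O$, and their defining ideals are stable under $g\mapsto g^{-1}$. They are therefore self-dual as ring class lattices. Under these identifications the dual of $j_m$ is a $\Lambda$-linear surjection $R_m/p^n\to R_0/p^n$, so it is the projection multiplied by a unit of $R_0$.

Consequently, for $m\gg 0$, the dual of $j_m$ preserves $H^1_f$ at $v$. By local duality so does $j_m$. This proves (4.4.1).

Fix such an $m$ and enlarge $E$ so that $R_m\otimes E$ is a sum of characters. By Theorem 4.3 the class $j_m(s)$ is Heegner. Restrict it to $K[\infty]$ and apply an $\mathcal O$-linear map $R_m\to R_0$ lifting a retraction of $j_m$. This shows that $s$ is Heegner. Taking the coefficient of the identity in $R_0=\mathcal O[\mathrm{Gal}(L/K)]$, we find that the original class restricts to an element of $\mathcal H$.

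The opposite inclusion holds because the $y_c$ are Selmer classes. ∎

**4.5. Proof of Corollary 1.5.** If $\bar\rho$ has solvable image, so does the representation on each $A[p^n]$. Any class in $H^1(\mathbf Q,A)$ is represented by a cocycle with values in some $A[p^n]$. It dies in the field cut out by this module and this cocycle, which is solvable.

If $\bar\rho$ has non-solvable image, choose $K$ satisfying (2), using Dirichlet's theorem, and apply Theorem 4.2. Ring class fields are metabelian over $\mathbf Q$, so (a) follows.

For (b), apply Theorem 4.2 to the image of $p^{-n}x$. The kernel of $H^1(L,V)\to H^1(L,A)$ is $H^1(L,T)$, which gives the congruence. ∎

## 5. Derivative classes and their reciprocity law

**5.1.** Fix $R$ as in Theorem 4.3. Let $\Sigma$ be the set of characters occurring in it, and let $c$ be the least common multiple of their conductors. For $M\ge1$ put
$$L_M=K[c]\Big(T/p^M,\ \mu_{p^M},\ \big(\mathcal O_K[1/Npc]^\times\big)^{1/p^M}\Big).$$
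This is a finite Galois extension of $\mathbf Q$. The roots of units are included to make the local conditions at bad places automatic.

**5.2. Definition.** A *Kolyvagin prime* is a prime $\ell\nmid NDpc$, together with a place of $\bar{\mathbf Q}$ above it, such that $\mathrm{Fr}_\ell=\tau$ on $L_M$.

Such a prime is inert in $K$, and $p^M$ divides both $\ell+1$ and $b_\ell$. The group $G_{K_\ell}$ acts trivially on $L_M$.

The group $G_\ell=\mathrm{Gal}(K[\ell]/K[1])=(\mathcal O_K/\ell)^\times/\mathbf F_\ell^\times$ is cyclic of order $\ell+1$. Fix an element $\sigma_\ell$ of the inertia group which maps to a generator.

For a class $x$ with coefficients in $T_R/p^M$, $T_{R^\vee}/p^M$ or $T_{\chi^{\pm1}}/p^M$ with $\chi\in\Sigma$, put $\partial_\ell x=x(\sigma_\ell)$. This vanishes exactly when $x$ is unramified at $\ell$. In that case put $\mathrm{loc}_\ell\,x=x(\mathrm{Fr}_\ell^2)$. If $x'$ is a class with dual coefficients which is unramified at $\ell$, the local Tate pairing of $x$ and $x'$ is $\langle\partial_\ell x,\mathrm{loc}_\ell\,x'\rangle$ up to a unit.

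**5.3. Construction of $\kappa_\chi(n)$.** Let $n$ be a product of distinct Kolyvagin primes and let $\chi\in\Sigma$. Set
$$D_\ell=\sum_{i=1}^{\ell}i\sigma_\ell^i\in\mathbf Z[G_\ell],\qquad D_n=\prod_{\ell\mid n}D_\ell.$$
We have $(\sigma_\ell-1)D_\ell=\ell+1-\sum_{g\in G_\ell}g$. So by Proposition 2.4(1), the class $D_ny_{c_\chi n}$ modulo $p^M$ is fixed by $\mathrm{Gal}(K[c_\chi n]/K[c_\chi])=\prod_{\ell\mid n}G_\ell$.

By Lemma 2.2 it descends uniquely to a class $\kappa'(n)\in H^1(K[c_\chi],T/p^M)$. Define
$$\kappa_\chi(n)=\mathrm{cor}_{K[c_\chi]/K}(\kappa'(n)\otimes1)\in H^1(K,T_\chi/p^M).$$
These classes are Heegner by construction, and $\kappa_\chi(1)$ is the reduction of $z_\chi$.

**5.4. Proposition.** *The class $\kappa_\chi(n)$ lies in $H^1_f$ at every place not dividing $n$.*

*Proof.* It suffices to prove this for $\kappa'(n)$. That class is unramified away from $Npcn$.

Let $w\mid Npc$ be a prime of $K[1]$. Its Frobenius in $G_\ell$ is the class of a generator of $N_{K[1]/K}w$. This generator lies in $\mathcal O_K[1/Npc]^\times$, so it is a $p^M$-th power modulo $\ell$. Hence the primes above $Npc$ split completely in the extension $L'/K[c_\chi]$ with group $\prod_{\ell\mid n}G_\ell/G_\ell^{p^M}$.

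Modulo $p^M$, the operator $D_n$ is a multiple of the norm from $K[c_\chi n]$ to $L'$. The restriction of $\kappa'(n)$ to $L'$ is therefore the reduction of an element of $\mathrm{Sel}(L',T)$. The claim follows. ∎

The next statement is Kolyvagin's relation; compare [Nek92, Proposition 10.2]. We prove it in the form we need, using the induced module as in [Rub00, Chapter 4].

**5.5. Theorem** (Reciprocity law). *For a Kolyvagin prime $\ell\nmid n$,*
$$\partial_\ell\,\kappa_\chi(n\ell)=\mathrm{Fr}_\ell\cdot\mathrm{loc}_\ell\,\kappa_\chi(n).$$

*Proof.* Put $F=K[c_\chi n]$ and $F'=K[c_\chi n\ell]$. Write $\sigma=\sigma_\ell$, $\Phi=\mathrm{Fr}_\ell^2$ and $\mathsf N=\sum_{i=0}^\ell\sigma^i$. Fix $g\in G_K$, and let $y$, $y'$ be cocycles representing $gD_ny_{c_\chi n}$ and $gD_ny_{c_\chi n\ell}$. Let $\kappa\in H^1(F,T/p^M)$ be the descent of $D_\ell y'$. Corestriction is a sum over conjugates, so it is enough to show that $\kappa(\sigma)\equiv\mathrm{Fr}_\ell\,y(\Phi)$ modulo $p^M$.

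Embed $T$ in the induced module $\mathcal I$ of continuous maps $G_F\to T$. Choose $d,d'\in\mathcal I$ with coboundaries $y$ and $y'$. By Proposition 2.4(1) we have $\mathsf Nd'-b_\ell d\in T+\mathcal I^{G_F}$. The norm $\mathcal I^{G_{F'}}\to\mathcal I^{G_F}$ is onto, so we may adjust $d'$ to arrange that
$$t:=\mathsf Nd'-b_\ell d\in T.$$
The class $\kappa$ is represented by the coboundary of $D_\ell d'$ modulo $p^M$. As $y'$ vanishes on inertia, $\sigma^{\ell+1}$ fixes $d'$. Hence
$$\kappa(\sigma)=(\ell+1)d'-\mathsf Nd'\equiv-t\pmod{p^M}.$$

On the decomposition groups at our place, $y$ and $y'$ are the coboundaries of
$$w=(\Phi-1)^{-1}y(\Phi)\in V,\qquad w'=(\Phi-1)^{-1}y'(\Phi)\in V.$$
So the element
$$\mathsf N(d'-w')-b_\ell(d-w)=t-(\ell+1)w'+b_\ell w$$
of $V$ is fixed by $G_{K_\ell}$, and must be zero.

Proposition 2.4(2) says that $w'\equiv\mathrm{Fr}_\ell\,w$ modulo $T$. Using (2.1.1), we obtain modulo $p^MT$
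$$t\equiv\big((\ell+1)\mathrm{Fr}_\ell-b_\ell\big)w=\ell\,\mathrm{Fr}_\ell^{-1}(\Phi-1)w\equiv-\mathrm{Fr}_\ell\,y(\Phi).\qquad∎$$

## 6. The Euler system argument

**6.1.** In this section $O(1)$ denotes a non-negative integer bounded in terms of $f$, $E$, $K$ and $R$ only. It depends neither on $M$ nor on any choice of Kolyvagin primes.

Put $H=G_{L_M}$. An element $g\in\mathcal P$ with $\rho(g)=-1$ is central in $\mathrm{Gal}(L_M/K)$. Hence restriction to $H$ is injective on $H^1(K,-)$ for all the coefficient modules in 5.2.

For such a class $x$ and $h\in H$, set
$$x[h]=x\big((\tau h)^2\big)=x(h)+x(\tau h\tau).$$
This is additive in $h$. Given $h$ and finitely many classes, Chebotarev's theorem provides infinitely many Kolyvagin primes $\ell$ with $\mathrm{loc}_\ell\,x=x[h]$ for each of these classes.

Conjugation by $\tau$ gives an isomorphism $x\mapsto x^\tau$ from $\mathrm{Sel}(K,T_\chi/p^M)$ to $\mathrm{Sel}(K,T_{\chi^{-1}}/p^M)$. It preserves $o(\mathrm{loc}_\ell\,x)$.

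**6.2. Lemma.**

1. *If $0\ne x\in H^1(K,T_{R^\vee}/p^M)$, then $x[h]\ne0$ for some $h\in H$.*
2. *Let $\chi$ or $\chi^{-1}$ belong to $\Sigma$. For $x\in H^1(K,T_\chi/p^M)$ we have $\max_h o(x[h])\ge o(x)-O(1)$.*
3. *For $\chi$ as in (2), let $x_1,x_2\in H^1(K,T_\chi/p^M)$, and suppose that $p^u$ kills their module of relations in $(\mathcal O/p^M)^2$. Then the $\mathcal O$-span of the pairs $(x_1[h],x_2[h])$ contains $p^{u+O(1)}(T/p^M)^2$.*

*Proof.* (1) Suppose that $x[h]=0$ for all $h$. For $g\in\mathcal P$ we get
$$0=x[ghg^{-1}]=\big(\rho(g)-\rho(\tau g\tau)\big)x(h).$$
By Lemma 2.2 the span of $x(H)$ has the form $T\otimes\mathcal Y$, and $\mathcal Y\ne0$. So $\bar\rho(\tau)$ commutes with $\bar\rho(\mathcal P)$ and is scalar. This is absurd, since its eigenvalues are $1$ and $-1$.

(2), (3) Let $x_1,\dots,x_k$ be the given classes, with $k=1$ or $2$. On $H$ we have $x_i^\tau(h)=\tau x_i(\tau h\tau)$, so $x_i[h]=x_i(h)+\tau x_i^\tau(h)$. Let
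$$\mathcal X\subset(T_\chi/p^M)^k\oplus(T_{\chi^{-1}}/p^M)^k$$
be the span of the elements $\big((x_i(h))_i,(x_i^\tau(h))_i\big)$. It is stable under $G_K$. Let $\mathcal X_1$ be its first projection.

Choose $g_0$ with $\delta=\chi(g_0)-\chi(g_0)^{-1}\neq0$. By Lemma 2.2, some element of $\mathcal O[G_K]$ acts as the scalar $\chi(g_0)$ on $T_\chi$ and as $\chi(g_0)^{-1}$ on $T_{\chi^{-1}}$. Hence $\delta\mathcal X_1\oplus0\subset\mathcal X$, and the span of the $(x_i[h])_i$ contains $\delta\mathcal X_1$.

Again by Lemma 2.2, $\mathcal X_1=T\otimes\mathcal Y$ for a submodule $\mathcal Y\subset(\mathcal O/p^M)^k$. Since restriction to $H$ is injective, the annihilator of $\mathcal Y$ is the module of relations among the $x_i$. Both assertions now follow by duality over $\mathcal O/p^M$. ∎

The following elementary lemma lets us impose several conditions on the same prime.

**6.3. Lemma.** *Let $B$ be a finite abelian $p$-group, and let $q_1,\dots,q_k$ be maps from $B$ to finite $\mathbf Z_p$-modules, each additive or a quadratic form. Let $h_0\in B$ and $p^j>2k$. Then some $h\in h_0+pB$ satisfies*
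$$o(q_i(h))\ge\max_{h'\in B}o(q_i(h'))-2j-2\qquad\text{for all }i.$$

*Proof.* Let $h_i$ attain the $i$-th maximum, and consider $h=h_0+p\sum_i n_ih_i$ with $0\le n_i<p^j$. As a function of $n_i$, the value $q_i(h)$ is a polynomial of degree $\epsilon\in\{1,2\}$ with leading coefficient $p^\epsilon q_i(h_i)$.

By Lagrange interpolation, $p^{2j+\epsilon}q_i(h_i)$ is a $\mathbf Z_p$-combination of any $\epsilon+1$ of these values. So, once the other variables are fixed, the $i$-th inequality fails for at most two values of $n_i$. The proportion of tuples violating some inequality is at most $2k/p^j<1$. ∎

**6.4. The first auxiliary prime.** For $\chi\in\Sigma$ the class $z_\chi$ has infinite order, so $o(\kappa_\chi(1))\ge M-O(1)$. Apply Lemmas 6.2(2) and 6.3, with $B$ a suitable finite quotient of $H$. We obtain a Kolyvagin prime $\ell_0$ such that, for all $\chi\in\Sigma$,
$$o\big(\partial_{\ell_0}\kappa_\chi(\ell_0)\big)=o\big(\mathrm{loc}_{\ell_0}\kappa_\chi(1)\big)\ge M-O(1). \tag{6.4.1}$$
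The equality is Theorem 5.5. As $\kappa_\chi(1)$ is unramified at $\ell_0$, it follows that the module of relations between $\kappa_\chi(1)$ and $\kappa_\chi(\ell_0)$ is killed by $p^{O(1)}$.

Put $w_\chi=\partial_{\ell_0}\kappa_\chi(\ell_0)$ and $w'_\chi=\mathrm{loc}_{\ell_0}\kappa_\chi(1)^\tau$. These two elements of $T/p^M$ are orthogonal by global reciprocity, and both have $o\ge M-O(1)$. The pairing is perfect and alternating on a module of rank two, so a primitive vector spans its own orthogonal complement. Consequently, for any $u,u'\in\{w_\chi,w'_\chi\}$,
$$p^{O(1)}u^\perp\subset\mathcal Ou'. \tag{6.4.2}$$

**6.5. Lemma.** *There is $e_1=O(1)$ with the following property. Call a Kolyvagin prime $\ell\ne\ell_0$ good if, for every $\chi\in\Sigma$,*
$$\mathcal O\,\partial_\ell\kappa_\chi(\ell)+\mathcal O\,\partial_\ell\kappa_\chi(\ell_0\ell)\supset p^{e_1}(T/p^M).$$

1. *If $x\in H^1(K,T_{R^\vee}/p^M)$ has order $p$, there is a good prime $\ell$ with $\mathrm{loc}_\ell\,x\ne0$.*
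2. *If $\chi\in\Sigma$ and $x\in H^1(K,T_{\chi^{-1}}/p^M)$, there is a good prime $\ell$ with $o(\mathrm{loc}_\ell\,x)\ge o(x)-e_1$.*

*Proof.* Consider the quadratic forms
$$q_\chi(h)=\langle\kappa_\chi(1)[h],\kappa_\chi(\ell_0)[h]\rangle.$$
If $p^u$ kills all values of $q_\chi$, then by polarisation it kills $\langle a,b\rangle$ for every $(a,b)$ in the $\mathcal O$-span of the pairs $(\kappa_\chi(1)[h],\kappa_\chi(\ell_0)[h])$. So 6.4 and Lemma 6.2(3) give $\max_h o(q_\chi(h))\ge M-O(1)$.

Suppose that $h$ satisfies $o(q_\chi(h))\ge M-O(1)$ for all $\chi\in\Sigma$. We have $\mathcal Oa+\mathcal Ob\supset\langle a,b\rangle(T/p^M)$ for all $a,b\in T/p^M$. By Theorem 5.5, the primes attached to $h$ in 6.1 are therefore good, for a suitable $e_1=O(1)$.

For (1), choose $h_0$ with $x[h_0]\ne0$ by Lemma 6.2(1), and apply Lemma 6.3 to the $q_\chi$. Since $px=0$, we have $x[h]=x[h_0]$ for the resulting $h$.

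For (2), apply Lemma 6.3 to the $q_\chi$ together with $h\mapsto x[h]$, and use Lemma 6.2(2). ∎

**6.6. Lemma.** *For $\chi\in\Sigma$ we have $p^{O(1)}\mathrm{Sel}(K,T_\chi/p^M)\subset\mathcal O\,\kappa_\chi(1)$.*

*Proof.* Let $s$ be a Selmer class. Global reciprocity for $\kappa_\chi(\ell_0)$ and $s^\tau$ gives $\mathrm{loc}_{\ell_0}s^\tau\in w_\chi^\perp$. By (6.4.2) there are $a=O(1)$ and $\alpha\in\mathcal O$ such that
$$x=p^as^\tau-\alpha\,\kappa_\chi(1)^\tau$$
is locally trivial at $\ell_0$.

Let $\ell$ be a good prime. Global reciprocity for $x$ and each of $\kappa_\chi(\ell)$, $\kappa_\chi(\ell_0\ell)$ has a single term, the one at $\ell$. So $\mathrm{loc}_\ell\,x$ is orthogonal to $p^{e_1}(T/p^M)$, which means that $p^{e_1}\mathrm{loc}_\ell\,x=0$. Choosing $\ell$ as in Lemma 6.5(2), we get $p^{2e_1}x=0$. Now conjugate by $\tau$. ∎

**6.7. Proposition.** *There is $e=O(1)$ such that, for every $M$, some finite set $Q$ of Kolyvagin primes satisfies:*

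1. *$\mathrm{Sel}_Q(K,T_{R^\vee}/p^M)=0$;*
2. *for every $\chi\in\Sigma$, all elements of $p^e\,\mathrm{Sel}^Q(K,T_\chi/p^M)$ are Heegner.*

*Proof.* For each element of order $p$ in the finite group $\mathrm{Sel}(K,T_{R^\vee}/p^M)$, choose a good prime as in Lemma 6.5(1). Let $Q$ consist of these primes and $\ell_0$. Then (1) holds.

Let $x\in\mathrm{Sel}^Q(K,T_\chi/p^M)$. For $\ell\in Q\smallsetminus\{\ell_0\}$, the classes $\kappa_\chi(\ell)$ and $\kappa_\chi(\ell_0\ell)$ satisfy the Selmer condition outside $\{\ell_0,\ell\}$, by Proposition 5.4. As these primes are good, we can subtract a combination of such classes from $p^{e_1}x$ to remove the ramification at all of them simultaneously. This leaves a class
$$x'\in\mathrm{Sel}^{\{\ell_0\}}(K,T_\chi/p^M).$$

Global reciprocity for $x'$ and $\kappa_\chi(1)^\tau$ shows that $\partial_{\ell_0}x'$ is orthogonal to $w'_\chi$. By (6.4.2), $p^{O(1)}x'$ differs from a multiple of $\kappa_\chi(\ell_0)$ by an element of $\mathrm{Sel}(K,T_\chi/p^M)$. Lemma 6.6 now gives (2). None of the exponents depends on the size of $Q$. ∎

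**6.8. Proof of Theorem 4.3.** Since $R\otimes E$ is a sum of characters, there is $d=O(1)$ such that multiplication by $p^d$ on $R$ is a sum of equivariant maps, each factoring through some $\chi\in\Sigma$.

Let $s\in\mathrm{Sel}(K,A_R)$ be killed by $p^n$. Take $M=n+d+e$, and choose $Q$ as in Proposition 6.7. By Lemma 3.2 the group $\mathrm{Sel}^Q(K,A_R)[p^M]$ is free over $\mathbf Z/p^M$. Hence $s=p^{d+e}x$ for some $x$ in this group.

The class $p^dx$ is a sum of images of elements of the groups $\mathrm{Sel}^Q(K,T_\chi/p^M)$. By Proposition 6.7(2), $s=p^e(p^dx)$ is Heegner. ∎
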